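\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\Zp}{\bZ[1/p]}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Ub}{\overline U}
\newcommand{\Pb}{\overline P}
\newcommand{\Nb}{\overline N}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\sg}{\sigma}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{Finiteness of Hecke algebras of $p$-adic covering groups}
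\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finite central extension of a connected reductive group over a non-archimedean local field of residue characteristic $p$, and let $R$ be a noetherian ring in which $p$ is invertible. We prove that the Hecke algebras of $G$ over $R$ are finite modules over finitely generated centers, and that Bernstein's second adjointness holds over $R$. There is no restriction on $p$ or on the degree of the cover. For linear groups, theorems of this kind were obtained by Dat, Helm, Kurinczuk and Moss from the work of Fargues and Scholze. Our proof uses only Bruhat--Tits theory and the complex Bernstein center. It adapts Boyarchenko's reduction process for unipotent groups to the Moy--Prasad filtrations.
\end{abstract}

\section{Introduction}

In the 1980s Bernstein proved two basic theorems on smooth complex representations of a reductive $p$-adic group. The Hecke algebra of a compact open subgroup is a finite module over its center, which is a finitely generated algebra \cite{BD}. Parabolic induction has a right adjoint, the Jacquet functor of the opposite parabolic subgroup \cite{Be,Bu}. The complex theory applies also to finite central extensions, such as the metaplectic groups.

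Congruences between automorphic forms lead one to replace $\bC$ by a ring in which only $p$ is inverted \cite{Vi}. Cuspidal representations then no longer split off, and Bernstein's proofs break down. Dat \cite{Da} showed that second adjointness implies that Hecke algebras are noetherian. Using the available constructions of types, he proved it for $GL_n$, for classical groups with $p\neq2$, and for suitable tame groups. Helm \cite{He} determined the integral center for $GL_n$. Finally Dat, Helm, Kurinczuk and Moss \cite{DHKM} treated all reductive groups. They proved finiteness over noetherian $\bZ_\ell$-algebras, $\ell\neq p$, and second adjointness over $\Zp$. Their central elements are the excursion operators of Fargues and Scholze \cite{FS}; see \cite{Sc} for the independence of $\ell$.

That argument concerns linear groups. We know of no proof of either theorem for general nonlinear covers. Dat's route requires types, which for wild covers are known in special cases only (see \cite{KT}). In this article we prove both theorems for every finite central extension.

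The method comes from Boyarchenko's work on unipotent groups over finite fields \cite{Bo}. His reduction process extends a character step by step along normal subgroups, adjusting each extension by a character of an abelian quotient, until it reaches an ``admissible pair''. The idempotents of these pairs detect every irreducible representation, and they satisfy a disjointness condition of Mackey type. We run a process of this kind along the Moy--Prasad filtration. Where Boyarchenko passes to a normalizer, we move the base point in the building. The outcome is again a family of idempotents that detects every representation and satisfies a Mackey condition. They live on pro-$p$ groups, so they are available as soon as $p$ is invertible. We do not need the sheaves of \cite{Bo}.

Several other ideas are borrowed. Moving the base point to lower the level goes back to Moy and Prasad \cite{MP}. Lemma \ref{l:iwahori} is due to Dat \cite{Da} and to Crisp, Meir and Onn \cite{CMO}. Lemma \ref{l:serre} is a form of Serre's criterion for complete reducibility \cite{Se}. The proof of Proposition \ref{p:wall} is modelled on Howlett and Lehrer \cite{HL}. The passage from finiteness to second adjointness follows Bernstein and \cite{DHKM}. We prove all of these in the form needed here.

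\section{Main definitions and results}

\subsection{Conventions}
Let $F$ be a non-archimedean local field of any characteristic, with residue characteristic $p$ and uniformizer $\varpi$. Let $\bG$ be a connected reductive $F$-group. A \emph{covering group} is a topological central extension
\[
1\longrightarrow\mu\longrightarrow G\longrightarrow\bG(F)\longrightarrow1
\]
with $\mu$ finite. Parabolic and Levi subgroups of $G$ are the preimages of those of $\bG(F)$; Levi subgroups are again covering groups. The unipotent radical of a parabolic subgroup has a canonical lifting $U\subset G$, compatible with conjugation and inclusions \cite[Appendix I]{MW}. Thus $P=M\ltimes U$. The opposite group is written $\Pb=M\Ub$, and $\delta_P(m)=|\det(\operatorname{Ad}m\,|\operatorname{Lie}U)|$.

Coefficient rings are commutative $\Zp$-algebras, and all modules are smooth. A compact pro-$p$ subgroup $J$ defines an averaging projector $e_J$. The Jacquet functor $V\mapsto V_U$ is exact. It and the induction functor $\ind_P^G$ are not normalized. A module $V$ is \emph{cuspidal} if $V_U=0$ for all $P\neq G$.

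\subsection{Finiteness and second adjointness}
For a compact open subgroup $K\subset G$, put $\cH_R(G,K)=\End_{RG}(R[G/K])$.

\begin{thm}[Main Theorem 1]\label{t:finite}
Let $G$ be a covering group, $K$ a compact open subgroup and $R$ a noetherian $\Zp$-algebra. The center of $\cH_R(G,K)$ is a finitely generated $R$-algebra, and $\cH_R(G,K)$ is a finite module over it. In particular $\cH_R(G,K)$ is noetherian.
\end{thm}

\begin{thm}[Main Theorem 2]\label{t:adjoint}
Let $G$ be a covering group, $P=MU$ a parabolic subgroup and $R$ any $\Zp$-algebra. For smooth $RM$-modules $W$ and smooth $RG$-modules $V$, there is a functorial isomorphism
\[
\Hom_{RG}\bigl(\ind_P^G(\delta_P\otimes W),V\bigr)\cong\Hom_{RM}(W,V_{\Ub}).
\]
\end{thm}

\subsection{Supports of cuspidal modules}
Both theorems rest on the following estimate. Let $(X,d)$ be the reduced building of $\bG$, and fix $o\in X$. The Moy--Prasad subgroups are recalled in \S\ref{ss:MP}.

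\begin{thm}\label{t:support}
There is a constant $c$ with the following property. Let $n\geq1$, and let $K\subset G_{o,0+}$ be an open subgroup containing $U_{o,n}$ for every unipotent radical $U$. If $d(o,go)>cn$, then $e_Kge_K$ acts by zero on every cuspidal $\Zp G$-module.
\end{thm}

The essential point is that the bound is the same for all cuspidal modules, including torsion modules of unbounded length.

\begin{rem}
For $\mu=1$ and complex coefficients, a bound linear in $n$ is the support property of Finis, Lapid and M\"uller \cite{FLM}. They derive from it their conjectural bound on the degrees of intertwining operators. We do not use this.
\end{rem}

\section{The structure of the proofs}

\subsection{Step 1}
To an irreducible representation of $G_{x,r}$ we attach the set of directions at $x$ whose unipotent groups fix a nonzero vector. We single out a class of \emph{polystable} representations. For them this set is convex and contains an opposite of each of its points. We also show that polystability survives transport along flats (Section \ref{s:polystable}).

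\subsection{Step 2}
The reduction process shows that every nonzero representation of $G$ contains a polystable representation of some $G_{x,0+}$ (Section \ref{s:reduction}).

\subsection{Step 3}
Let $E_x$ be the projector onto the polystable part for $G_{x,0+}$. We prove the Mackey condition: on a cuspidal module, $E_xE_y=0$ whenever $x\neq y$. This gives Theorem \ref{t:support} (Section \ref{s:mackey}).

\subsection{Step 4}
We write down a large subring of the complex Bernstein center. By induction on the rank, its failure to preserve integrality is cuspidal. Theorem \ref{t:support} then shows that the failure is finite, and an Adams operation removes it. The main theorems follow (Section \ref{s:proofs}).

\section{Preliminaries on the building}

\subsection{Moy--Prasad subgroups}\label{ss:MP}
A maximal split torus $S$ of $\bG$ has an apartment $A_S\subset X$, which is an affine space under a Euclidean space $\fa_S$. A vector $\la\in\fa_S$ defines a parabolic subgroup $P(\la)=M(\la)U(\la)$, where $U(\la)$ is generated by the root groups with $\alpha(\la)>0$. For a Levi subgroup $M$ containing $S$, let $\fa_M\subset\fa_S$ be the common kernel of the roots of $M$. A vector $\la\in\fa_M$ is \emph{generic} if $M(\la)=M$. We call $M$ \emph{adapted to $x$} if it contains some $S$ with $x\in A_S$.

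Let $G_{x,0}$ be the preimage in $G$ of the parahoric subgroup at $x$. For $r>0$, the preimage of the Moy--Prasad subgroup of level $r$ is the direct product of a pro-$p$ group $G_{x,r}$ and the prime-to-$p$ part of $\mu$. We put
\[
G_{x,r+}=\bigcup_{s>r}G_{x,s},\qquad H_x=G_{x,0+},\qquad J_{x,r}=J\cap G_{x,r}\quad(J\subset G).
\]
A \emph{level} is a real number $r>0$ or a symbol $r+$ with $r\geq0$. We use the following standard facts \cite{BT,MP,KP}. They pass from $\bG(F)$ to $G$ because the lifted unipotent groups are unions of pro-$p$ groups.

\begin{enumerate}[(F1)]
\item We have $gG_{x,r}g^{-1}=G_{gx,r}$ and $[H_x,G_{x,r}]\subset G_{x,r+}$. The filtration has finitely many jumps in a bounded interval, and $G_{x,s}=G_{x,r}$ for $s$ slightly less than $r>0$. The group $H_x$ fixes a neighborhood of $x$, and $G_{x,0}$ fixes the facet of $x$ pointwise. For large $r$, a given open subgroup of $G$ contains $U_{x,r}$ for all $U$.
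\item Let $x\in A_S$ and $r>0$. Then $G_{x,r}$ is the product, in any order and with unique factorization, of a subgroup of the minimal Levi subgroup that is independent of $x\in A_S$, and of subgroups $U_{\alpha,x,r}$ of the nondivisible root groups. The latter are generated by the groups of the affine roots $\psi$ with $\psi(x)\geq r$. For $r\geq0$, the group $U(\la)_{x,r}$ is the product of the $U_{\alpha,x,r}$ with $\alpha(\la)>0$, and $U(\la)_{x,0}$ is the stabilizer of $x$ in $U(\la)$. Up to adding integers there are finitely many affine roots.
\item Any two facets lie in an apartment. Two apartments that meet are conjugate by an element lying in $G_{y,0}$ for all $y$ in their intersection. Every parabolic subgroup has a Levi factor adapted to $x$. If $M$ is adapted to $x$, the flat $x+\fa_M$ does not depend on the choice of $S$ in $M$ with $x\in A_S$.
\end{enumerate}

In particular, at every level $G_{x,r}=\Ub_{x,r}M_{x,r}U_{x,r}$ for adapted $M$. If $y=x+\la$ and $P(\la)=MU$, then for all $r\geq0$
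\begin{equation}\label{e:move}
M_{y,r}=M_{x,r},\qquad U_{x,r}\subset U_{y,r+},\qquad\Ub_{y,r}\subset\Ub_{x,r+}.
\end{equation}
If moreover $\la$ is small, then
\begin{equation}\label{e:near}
G_{y,r}=\Ub_{x,r+}M_{x,r}U_{x,r},\qquad G_{y,r+}=\Ub_{x,r+}M_{x,r+}U_{x,r}.
\end{equation}

\subsection{Directions}
Let $C_x$ be the tangent cone of $X$ at $x$, whose points we call \emph{directions}. It is the union of the spaces $\fa_S$ with $x\in A_S$, which we call its apartments. The hyperplanes of \emph{all} the roots of $S$ divide $\fa_S$ into \emph{facets}. By (F3) this division is consistent on overlaps, and any two facets lie in an apartment. Two directions are \emph{opposite} if they are $\la$ and $-\la$ in some apartment. The group $H_x$ acts trivially on $C_x$.

If $\la$ lies in two apartments, then by (F3) and \eqref{e:near} the two resulting groups $P(\la)$ are conjugate under $H_x$. Conversely, a parabolic subgroup determines a facet, formed by the directions from $x$ toward its facet at infinity. So facets of $C_x$ correspond bijectively to $H_x$-conjugacy classes of parabolic subgroups. Larger facets correspond to smaller subgroups.

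\begin{defin}
A union $Y\subset C_x$ of closed facets is \emph{completely reducible} if any two of its points lie in a subspace $\fa_L\subset Y$, with $L$ adapted to $x$, whose generic facets are maximal in $Y$.
\end{defin}

Such a set contains an opposite of each of its points.

\begin{lem}\label{l:serre}
Let $Y\subset C_x$ be a convex union of closed facets. If $Y$ contains a subspace $\fa_M$ with a generic facet that is maximal in $Y$, then $Y$ is completely reducible.
\end{lem}

\begin{proof}
Let $g$ be a maximal facet of $Y$ and $h$ any facet of $Y$. In an apartment containing both, $h$ lies in the span of $g$. Otherwise a segment from $g$ toward $h$ would enter a facet of $Y$ with $g$ in its boundary. Hence all maximal facets have dimension $m=\dim\fa_M$. Call a subspace $\fa_L\subset Y$ of dimension $m$ a flat of $Y$.

We claim that if $g,h$ are maximal facets and $h$ lies in a flat $E$ of $Y$, then some flat of $Y$ contains both. This suffices: taking $E=\fa_M$ shows that every maximal facet lies in a flat, and then the claim applies to every pair.

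In an apartment containing $g$ and $h$, let $\ell(g,h)$ be the number of roots positive on $g$ and negative on $h$. We use descending induction on $\ell(g,h)$. If $h=-g$, the span of $g$ is the convex hull of $g\cup h$ and is the required flat. Otherwise $h$ has a face $w$ of codimension one whose span does not separate $g$ from $h$ in the span of $g$. Let $h'$ be the other $m$-dimensional facet of $E$ with face $w$. Segments from $w$ to $g$ begin in $h$, so a convex union of closed facets containing $g$ and $h'$ contains $h$. In an apartment containing $g$ and $h'$, the facets $h,h'$ lie in the span of $g$, on opposite sides of $w$. Thus $\ell(g,h')>\ell(g,h)$. By induction a flat of $Y$ contains $g$ and $h'$, and it also contains $h$.
\end{proof}

\section{Polystable representations}\label{s:polystable}

\subsection{Coefficients}
Let $\cO\subset\bC$ be the integral closure of $\Zp$. An irreducible complex representation $\rho$ of a pro-$p$ group $J$ is monomial. Its central idempotent $E_\rho$ is defined over $\cO$ and cuts out a matrix algebra over $\cO$. For an $\cO J$-module $V$ we put $V[\rho]=E_\rho V$, and we say that $V$ \emph{contains} $\rho$ if $V[\rho]\neq0$.

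Let $k$ be an algebraically closed field with a homomorphism $\cO\to k$. Base change identifies the irreducible representations of $J$ over $\bC$ and over $k$, and it preserves multiplicities in restrictions to closed subgroups. The notions below are defined by such multiplicities. We therefore write $\Irr(J)$ without reference to $k$.

\subsection{Iwahori decompositions}

\begin{lem}\label{l:iwahori}
Let $J=\Nb LN$ be a pro-$p$ group, written with unique factorization as a product of closed subgroups, where $L$ normalizes $N$ and $\Nb$.
\begin{enumerate}[(a)]
\item For $\te\in\Irr(L)$ there is a unique $\rho=i(\te)\in\Irr(J)$ such that $\rho^N$ and $\rho^{\Nb}$ contain $\te$. Both spaces are isomorphic to $\te$, and $e_{\Nb}$ and $e_N$ map each of them bijectively onto the other.
\item Every $\rho\in\Irr(J)$ with $\rho^N\neq0$ and $\rho^{\Nb}\neq0$ is of this form.
\item For a $kJ$-module $V$, we have $e_Ne_{\Nb}V[\te]=V[i(\te)]^N$. The same holds with $N$ and $\Nb$ interchanged.
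\end{enumerate}
\end{lem}

\begin{proof}
The restriction of $\ind_{LN}^J\te$ to $L\Nb$ is $\ind_L^{L\Nb}\te$. Hence
\[
\Hom_J(\ind_{LN}^J\te,\ind_{L\Nb}^J\te')=\Hom_L(\te,\te').
\]
So the sum over $\rho$ of the products of multiplicities $[\rho^N:\te]\,[\rho^{\Nb}:\te']$ is $1$ if $\te\cong\te'$ and $0$ otherwise. This gives (a) and (b), apart from the bijectivity. If $\rho^N\neq0$, then $\rho$ is spanned by $\Nb\rho^N$, so $e_{\Nb}\rho^N=\rho^{\Nb}$. The bijectivity and (c) follow.
\end{proof}

Fix $x$ and a level $r$, and write $H=H_x$. For a representation $\rho$ of $G_{x,r}$ we abbreviate $\rho^{U_{x,r}}$ to $\rho^U$. For $M$ adapted to $x$, the lemma defines
\[
i_M=i_{M,x}:\Irr(M_{x,r})\longrightarrow\Irr(G_{x,r}).
\]
For adapted $L\subset M$ it similarly defines $i_L^M:\Irr(L_{x,r})\to\Irr(M_{x,r})$.

The following observation is used repeatedly. Conjugation of $\rho$ by $P\cap H$ preserves the condition $\rho^U\neq0$, and conjugation by $U\cap H$ does not change the $M_{x,r}$-module $\rho^U$.

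\begin{lem}\label{l:split}
\begin{enumerate}[(a)]
\item The map $i_M$ does not depend on $P$, and $i_M\circ i_L^M=i_L$.
\item If $s\geq r$ and $\te$ contains $\te_s\in\Irr(M_{x,s})$, then $i_M(\te)$ contains $i_M(\te_s)$.
\item If $\rho^U\neq0$ and some $H$-conjugate of $\rho$ has nonzero $\Ub$-invariants, then $\rho$ is $H$-conjugate to some $i_M(\te)$.
\item If $\rho$ is $H$-conjugate to $i_M(\te)$ and $\rho^U\neq0$, then $\rho^U$ is conjugate to $\te$ under $M\cap H$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For nested parabolic subgroups, transitivity follows by taking invariants in stages. Two adjacent parabolic subgroups with Levi factor $M$ lie in a common parabolic subgroup, and they are opposite in its Levi factor. Since $i$ is symmetric in $N$ and $\Nb$, they define the same map. Any two are joined by a chain of adjacent ones.

(b) Take $v\neq0$ of type $\te_s$ in $i_M(\te)^U$. Its average over $\Ub_{x,r}$ is nonzero, hence so is its average over $\Ub_{x,s}$. Apply Lemma \ref{l:iwahori}(c).

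(c) Write the conjugating element as $\bar qu$ with $\bar q\in\Pb\cap H$ and $u\in U\cap H$. Then $u\rho$ has invariants under both $U$ and $\Ub$.

(d) Write $\rho=q\bar u\,i_M(\te)$ with $q\in P\cap H$ and $\bar u\in\Ub\cap H$. Then $\bar u\,i_M(\te)$ has nonzero $U$-invariants, and its $\Ub$-invariants are $\te$. So it equals $i_M(\te)$.
\end{proof}

\subsection{The main definition}
For $\rho\in\Irr(G_{x,r})$ and a level $s\geq r$, let $Y_s(\rho)\subset C_x$ be the set of $\la$ such that some $H$-conjugate of $\rho$ has a nonzero vector fixed by $U(\la)_{x,s}$. It is a union of closed facets. It increases with $s$ and equals $C_x$ for large $s$. It does not change if $\rho$ is replaced by a constituent of its restriction to $G_{x,s}$.

\begin{defin}
Let $L\subset M$ be Levi subgroups adapted to $x$. A representation $\eta\in\Irr(L_{x,s})$ is \emph{stable} if it has no nonzero vector fixed by $N_{x,s}$, for the unipotent radical $N$ of any proper parabolic subgroup of $L$. A representation $\te\in\Irr(M_{x,r})$ is \emph{polystable} if, for every level $s\geq r$, it contains some $i_L^M(\eta)$ with $L\subset M$ adapted to $x$ and $\eta\in\Irr(L_{x,s})$ stable.
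\end{defin}

The case $M=G$ is included, and the notion is invariant under conjugation. For example, let $G=GL_2(F)$, let $x$ be a vertex and $r$ a positive integer. A character of $G_{x,r}/G_{x,r+}$ is given by a matrix over the residue field. It is stable if the matrix has no eigenvector, and polystable if the matrix is semisimple.

\begin{lem}\label{l:maximal}
Let $\rho\in\Irr(G_{x,r})$ and let $L$ be adapted to $x$. Then $\fa_L\subset Y_r(\rho)$ if and only if $\rho$ is $H$-conjugate to some $i_L(\eta)$. In this case a given generic facet of $\fa_L$ is maximal in $Y_r(\rho)$ if and only if $\eta$ is stable.
\end{lem}

\begin{proof}
The first claim follows from Lemma \ref{l:split}(a),(c). Let $P=LU$ correspond to the generic facet. The facet fails to be maximal exactly when some $H$-conjugate $\rho'$ has invariants under the radical $U'$ of a parabolic subgroup strictly contained in $P$. These invariants are $(\rho'^{\,U})^{U'\cap L}$. Apply Lemma \ref{l:split}(d).
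\end{proof}

\subsection{Convexity}
The next proof contains the basic step of the reduction process: the extensions across one abelian layer differ by characters of that layer.

\begin{prop}\label{p:convex}
Let $r>0$ be real and $\rho\in\Irr(G_{x,r})$. If $Y_{r+}(\rho)$ is completely reducible, then $Y_r(\rho)$ is convex.
\end{prop}

\begin{proof}
Let $\la_1,\la_2\in Y_r(\rho)$. They lie in some $\fa_M\subset Y_{r+}(\rho)$. After conjugating $\rho$ by $H$, we may assume that it contains $i_M(\te_+)$ with $\te_+\in\Irr(M_{x,r+})$. Choose $\te\in\Irr(M_{x,r})$ containing $\te_+$, and put $\rho^0=i_M(\te)$. This also contains $i_M(\te_+)$. The group $A=G_{x,r}/G_{x,r+}$ is abelian, so $\rho=\rho^0\otimes\chi$ for some $\chi$ in the dual group $\widehat A$. Since $H$ acts trivially on $A$, the set
\[
\Gamma=\{\chi'\in\widehat A:\ \rho^0\otimes\chi'\text{ is $H$-conjugate to }\rho^0\}
\]
is a subgroup.

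By (F2), $A$ is the direct product of the images of the root groups and of the minimal Levi subgroup. For $\la\in\fa_M$, let $\pi_\la\chi'$ be the character that agrees with $\chi'$ on $U(\la)_{x,r}$ and is trivial on $P(-\la)_{x,r}$. The $\pi_\la$ are commuting projectors of $\widehat A$. We claim that, for all $\chi'$ and all $\la\in\fa_M$,
\begin{equation}\label{e:criterion}
\la\in Y_r(\rho^0\otimes\chi')\iff\pi_\la\chi'\in\Gamma.
\end{equation}

Write $P(\la)=LU$, so that $\rho^0=i_L(\eta)$ with $\eta=i_M^L(\te)$. If $\pi_\la\chi'\in\Gamma$, then $\rho^0\otimes\chi'$ is $H$-conjugate to $\rho^0\otimes\chi'(\pi_\la\chi')^{-1}$, which has $U$-invariants. Conversely, suppose that $(h\rho^0)\otimes\chi'$ has $U$-invariants. We may take $h\in\Ub\cap H$. Then $(h\rho^0)\otimes\pi_\la\chi'$ has $U$-invariants, and its $\Ub$-invariants are $\eta$. By Lemma \ref{l:iwahori} it equals $\rho^0$, so $\pi_\la\chi'\in\Gamma$. This proves \eqref{e:criterion}.

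Applying \eqref{e:criterion} to $\chi'\in\Gamma$ shows that every $\pi_\la$ preserves $\Gamma$. Now let $\la$ lie between $\la_1$ and $\la_2$. A root positive on $\la$ is positive on $\la_1$ or on $\la_2$. Hence, in additive notation,
\[
\pi_\la=\pi_\la(\pi_{\la_1}+\pi_{\la_2}-\pi_{\la_1}\pi_{\la_2}).
\]
Since $\pi_{\la_1}\chi$ and $\pi_{\la_2}\chi$ lie in $\Gamma$, so does $\pi_\la\chi$.
\end{proof}

\begin{prop}\label{p:cr}
If $\rho\in\Irr(G_{x,r})$ is polystable, then $Y_s(\rho)$ is completely reducible for all $s\geq r$.
\end{prop}

\begin{proof}
This is clear when $Y_s(\rho)=C_x$. Descend through the jumps of the filtration. At each jump, $Y_s(\rho)$ is convex by Proposition \ref{p:convex}, and Lemmas \ref{l:maximal} and \ref{l:serre} apply.
\end{proof}

\subsection{Transport along flats}

\begin{prop}\label{p:transport}
Let $M$ be adapted to $x$, let $\te\in\Irr(M_{x,r})$ and let $y\in x+\fa_M$. Then $i_{M,y}(\te)$ is polystable at $y$ if and only if $\te$ is polystable at $x$.
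\end{prop}

\begin{proof}
The points $x$ and $y$ define the same filtration of $M$ and the same adapted Levi subgroups of $M$. So we may take $y=x$. The ``if'' part follows from Lemma \ref{l:split}(a),(b).

Conversely, fix $s\geq r$ and a constituent $\te_s\in\Irr(M_{x,s})$ of $\te$. Put $\rho_s=i_M(\te_s)$, and let $\la\in\fa_M$ be generic. By Proposition \ref{p:cr}, both $\la$ and $-\la$ lie in some $\fa_L\subset Y_s(\rho_s)$ whose generic facets are maximal. By (F3), an apartment of $L$ through $x$ is carried to one of $M$ by an element of $G_{x+\eps\la,0}\cap G_{x-\eps\la,0}$, for small $\eps>0$. By \eqref{e:near} this group lies in $HM_{x,0}$. After conjugating $L$ by $H$, we may therefore assume that $L$ and $M$ share such an apartment. Then $L\subset M(\la)=M$.

By Lemma \ref{l:maximal}, $\rho_s$ is $H$-conjugate to $i_M(i_L^M\eta)$ with $\eta$ stable. By Lemma \ref{l:split}(d), $\te_s$ is conjugate to $i_L^M\eta$ under $M\cap H$.
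\end{proof}

\section{The reduction process}\label{s:reduction}

In this section $V$ is a smooth $kG$-module.

\begin{lem}\label{l:step}
Let $r\geq0$, and let $P$ be a parabolic subgroup with radical $U$. Let $v\in V$ be a nonzero vector that is fixed by $U_{x,r}$ and lies in the sum of the polystable isotypic components of $G_{x,r+}$. Then there are a Levi factor $M$ of $P$ adapted to $x$ and a polystable $\te_+\in\Irr(M_{x,r+})$ such that $e_{\Ub_{x,r+}}$ does not kill the $\te_+$-component of $v$.
\end{lem}

\begin{proof}
Choose $\rho_+\in\Irr(G_{x,r+})$ for which the component $v_0=E_{\rho_+}v$ is nonzero. Since $v_0$ is fixed by $U_{x,r+}$, the facet of $P$ lies in $Y_{r+}(\rho_+)$. By Proposition \ref{p:cr}, so does an opposite facet. Thus $\rho_+$ has invariants under the radical of an $H_x$-conjugate of some $\Pb$, where $P\cap\Pb$ is adapted to $x$. Since $H_x=(P\cap H_x)(\Ub\cap H_x)$, this conjugate is again opposite to $P$, with an adapted common Levi factor $M$.

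For this $M$ we have $\rho_+=i_M(\te_+)$, and $\te_+$ is polystable by Proposition \ref{p:transport}. The vector $v_0$ has type $\te_+$, and $e_{\Ub_{x,r+}}v_0\neq0$ by Lemma \ref{l:iwahori}(a). The claim follows, because $E_{\rho_+}$ commutes with $E_{\te_+}$ and $e_{\Ub_{x,r+}}$.
\end{proof}

\begin{thm}\label{t:exist}
If $V\neq0$, then $V$ contains a polystable representation of $H_x$ for some $x\in X$.
\end{thm}

\begin{proof}
Let $r_0$ be the infimum of the $r>0$ such that $V$ contains a polystable representation of some $G_{x,r}$. Such $r$ exist. Indeed, for large $s$ all the groups $U_{x,s}$ act trivially on a given irreducible representation of $H_x$ in $V$. Its constituents at level $s$ then have the form $i_L(\eta)$ with $L$ minimal.

\emph{We first show that $V$ contains a polystable representation of some $G_{x,r_0+}$.} Choose points $x_n$ that work at levels $r_n\to r_0$. Since $G$ acts cocompactly on $X$, we may assume that they lie in one apartment and converge to a point $x$. Choose $r>r_0$ such that $G_{x,r}=G_{x,r_0+}$ and no affine root takes the value $r$ at $x$. For $z=x_n$ with $n$ large, the following hold by (F2):
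\begin{itemize}
\item $G_{z,r}=G_{x,r}$, and $V$ contains some $\rho\in\Irr(G_{z,r})$ that is polystable at $z$;
\item affine roots that agree at $z$ agree at $x$, and those that vanish at $z$ vanish at $x$.
\end{itemize}
If $z=x$ we are done. Otherwise put $\nu=z-x$ and $P(\nu)=MU$.

Affine roots that agree at $z$ have the same slope along $\nu$. So for each $s$, either $U_{z,s}=U_{z,s+}$ or $\Ub_{z,s}=\Ub_{z,s+}$. Moreover $\nu$ is tangent to the facet of $z$, so $\nu$ and $-\nu$ are each other's only opposites in $C_z$. Suppose that both lie in $Y_{s+}(\rho)$, where $s\geq r$. Then one of them lies in $Y_s(\rho)$, and by Proposition \ref{p:cr} both do. By descending induction, $\pm\nu\in Y_r(\rho)$.

By Lemma \ref{l:split}(c), $V$ contains an $H_z$-conjugate of $\rho$ of the form $i_{M,z}(\te)$. Since $G_{z,r}=G_{x,r}$, this is the representation $i_{M,x}(\te)$. It is polystable at $x$ by Proposition \ref{p:transport}, as required.

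\emph{We now show that $r_0=0$.} Suppose not. Choose $\rho\in\Irr(G_{x,r_0})$ in $V$ lying over the polystable representation just found. Let $P$ be minimal among the parabolic subgroups with $\rho^U\neq0$; we allow $P=G$. Let $v\in\rho^U$ generate an irreducible representation $\te$ of $P_{x,r_0}/U_{x,r_0}$, and take $M$ and $\te_+$ from Lemma \ref{l:step}. As a representation of $M_{x,r_0}$, $\te$ is stable by the minimality of $P$. It contains $\te_+$, so it is polystable.

Put $y=x+\la$, where $\la\in\fa_M$ is small and $P(\la)=P$. We have $e_{\Ub_{x,r_0+}}v\neq0$. By \eqref{e:near} and Lemma \ref{l:iwahori}(c), $V$ contains $i_{M,y}(\te)\in\Irr(G_{y,r_0})$, which is polystable by Proposition \ref{p:transport}. But $G_{y,r_0}=G_{y,s}$ for $s$ slightly less than $r_0$. This contradicts the definition of $r_0$.
\end{proof}

\section{The Mackey condition}\label{s:mackey}

Let $E_x$ be the sum of the idempotents $E_\sg$ over all polystable $\sg\in\Irr(H_x)$. It acts on every smooth $\cO G$-module, and $gE_xg^{-1}=E_{gx}$. We call a parabolic subgroup $P=MU$ \emph{active} for $V$ if $(E_xV)^{U_{x,0}}\neq0$ for some $x$. This depends only on the conjugacy class of $P$.

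\subsection{Intertwining}

\begin{prop}\label{p:mackey}
Let $V$ be a smooth $\cO G$-module, and let $x\neq y$. If $E_xE_yV\neq0$, then the parabolic subgroups attached to the direction from $x$ to $y$ are active for $V$.
\end{prop}

\begin{proof}
Choose polystable $\sg\in\Irr(H_x)$ and $\sg'\in\Irr(H_y)$ with $E_\sg E_{\sg'}V\neq0$. Then $\sg$ and $\sg'$ have a common constituent on $J=H_x\cap H_y$. Let $s$ be the infimum of the $t>0$ such that $Y_t(\sg)$ contains the direction toward $y$ and $Y_t(\sg')$ contains the direction toward $x$. Both conditions hold at the level $s+$.

By Proposition \ref{p:cr}, $Y_{s+}(\sg')$ contains a direction opposite to the one toward $x$. Prolong the segment $[x,y]$ slightly in this direction, and choose an apartment containing the longer segment. Write $y=x+\la$ and $P(\la)=MU$ in it. Then $\sg'$ has a nonzero vector fixed by $N=U_{y,s+}$.

A nonzero idempotent of a matrix algebra over $\cO$ generates the unit ideal. So every $\sg'$-isotypic module is generated over $H_y$ by its $N$-fixed vectors. Now $H_y=\Ub_{y,0+}P_{y,0+}$. The second factor normalizes $N$, and the first lies in $J$ by \eqref{e:move}. Hence \emph{every $\sg'$-isotypic module is generated over $J$ by vectors fixed by $N\supset U_{x,s}$.}

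If $s>0$, then $U_{x,s}\subset J$, and a nonzero $J$-map $\sg'\to\sg$ shows that $\la\in Y_s(\sg)$. By symmetry both conditions hold at the level $s$. By (F1) they then hold slightly below $s$, a contradiction. So $s=0$. Since $E_xV[\sg']\neq0$, there are $j\in J$ and a vector $v$ fixed by $U_{x,0}$ with $E_xjv\neq0$. As $E_x$ commutes with $G_{x,0}$, the vector $E_xv$ is nonzero and is fixed by $U_{x,0}$.
\end{proof}

\subsection{Crossing walls}

\begin{prop}\label{p:wall}
Let $V$ be a smooth $kG$-module, and let $P$ be an active parabolic subgroup of minimal dimension, with radical $U$. Then $V_U\neq0$.
\end{prop}

\begin{proof}
We may assume $P\neq G$. Apply Lemma \ref{l:step} with $r=0$. By \eqref{e:near} and Lemma \ref{l:iwahori}(c), we obtain $M$ and a polystable $\te\in\Irr(M_{x,0+})$ such that $V$ contains $i_{M,y}(\te)\in\Irr(H_y)$ for $y=x+\eps\la$. Here $\la\in\fa_M$, $P(\la)=P$, and $\eps>0$ is small.

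Let $A$ be an apartment of $M$ containing the flat $\Phi=x+\fa_M$. The affine roots that are not constant on $\Phi$ divide it by walls into chambers. For $y$ in a chamber $c$, the group $H_y$ and the representation $\rho_c=i_{M,y}(\te)$ depend only on $c$. By Proposition \ref{p:transport}, $\rho_c$ is polystable at every $y\in c$. Put
\[
U_c=U\cap H_y,\qquad V_c=V[\rho_c]^{U_c}.
\]
Choose a ray in the direction $\la$ that starts in the chamber of $x+\eps\la$ and crosses walls one at a time. The groups $U_c$ increase along it and exhaust $U$, and the first $V_c$ is nonzero. So it suffices to prove that, for consecutive chambers $c,c'$, the projector $e_{U_{c'}}$ maps $V_c$ injectively into $V_{c'}$.

Let $z$ be the crossing point. Write $U_0,U_+,\Ub_0,M_+$ for $U_{z,0},U_{z,0+},\Ub_{z,0},M_{z,0+}$. For $y\in c$ and $y'\in c'$, \eqref{e:near} gives
\[
U_c=U_+,\qquad U_{c'}=U_0,\qquad H_y=U_+M_+\Ub_0\supset H_z,\qquad H_{y'}=U_0H_z.
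\]
Any $v\in V_c$ equals $e_{U_+}v_1$ for some $\Ub_0$-fixed vector $v_1\in V[\rho_c]$. Then $e_{U_0}v=e_{U_0}v_1$, which lies in $V_{c'}$ by Lemma \ref{l:iwahori}(c).

Suppose that $e_{U_0}v=0$. The $H_y$-module $W$ generated by $v_1$ contains $v$ and is spanned by $U_+M_+v_1$. Hence
\begin{equation}\label{e:killed}
e_{U_0}W=0.
\end{equation}
Let $E=E_{\rho_c}$. We have $Ev=v$ and $\sum_{u\in U_0/U_+}uv=0$. So $v=0$ will follow once we show that $Euv=0$ for all $u\in U_0\setminus U_+$. Assume that $Euv\neq0$ for such a $u$.

Write $\la=w+\nu$, with $w$ parallel to the wall and $\nu$ orthogonal to it in $\fa_M$. Near $z$ the wall lies in the facet of $z$. So $G_{z,0}$ fixes the directions parallel to the wall.

\emph{We claim that $u(-\nu)$ is opposite to $-\nu$ in $C_z$.} Take $y_1=z-\eps\la$ and $y_2=z-\delta\la$ in $c$, with $\delta$ much smaller than $\eps$. Our assumption gives $E_{y_1}E_{uy_2}V\neq0$. By (F3) there are $g\in G_{y_1,0}$ and a vector $\xi$ such that $g^{-1}uy_2=z+\delta\xi\in A$ for all small $\delta$. By Proposition \ref{p:mackey}, $P(\eps\la+\delta\xi)$ is active. It is contained in $P$, so it equals $P$ by minimality. Thus $\xi\in\fa_M$.

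The element $g^{-1}u\in G_{z,0}$ sends $-\la$ to $\xi$. It preserves lengths and scalar products with the directions of the wall, so $\xi=-w\pm\nu$. The element $g$ fixes $c$ pointwise. If $\xi=-w-\nu$, then $u$ fixes $y_2$, and so $u\in U_+$, which is excluded. Hence $\xi=-w+\nu$. Taking midpoints with $w$, we get $u(-\nu)=g\nu$. Since $g(-\nu)=-\nu$, the claim follows.

Consequently $u^{-1}(-\nu)$ is also opposite to $-\nu$. By (F3) it is the image of $\nu$ under an element of $G_{y,0}=\Ub_0M_{z,0}U_+$. The last two factors fix $\nu$, so $u^{-1}(-\nu)=\bar u\nu$ with $\bar u\in\Ub_0$. Put $n=\bar u^{-1}u^{-1}$. This element fixes the wall near $z$ and sends $-\nu$ to $\nu$. So it maps $c$ to $c'$, near $z$, by the reflection in the wall.

In particular $n\rho_c$ is a representation of $H_{y'}$. The set $Y_{0+}(\rho_c)$ contains all of $\fa_M$, and $n$ carries the direction $w-\nu$ at a point of $c$ to the direction $\la$ at a point of $c'$. Therefore $n\rho_c$ has a nonzero $U_0$-fixed vector.

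Let $E'=nEn^{-1}$ be its idempotent. If $E'v'\neq0$ for some $v'\in W$, then $e_{U_0}hE'v'\neq0$ for some $h\in H_{y'}=U_0H_z$. We may take $h\in H_z\subset H_y$. Then $e_{U_0}hv'\neq0$, contrary to \eqref{e:killed}. So $E'W=0$, and
\[
Euv=n^{-1}E'\bar u^{-1}v=0.
\]
This contradiction completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:support}}
Since $\cO$ is faithfully flat over $\Zp$, we may take $V$ to be a cuspidal $\cO G$-module. A simple $\cO G$-module is a vector space over the fraction field of a quotient domain of $\cO$, and that field is algebraically closed. So the preceding results apply to the simple subquotients of $V$.

No proper parabolic subgroup is active for $V$. Indeed, let $v\neq0$ lie in $(E_xV)^{U_{x,0}}$. Then $P$ is active for a simple quotient of the module generated by $v$. That quotient is cuspidal, so $P=G$ by Proposition \ref{p:wall}. Proposition \ref{p:mackey} now gives
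\[
E_xE_yV=0\qquad(x\neq y).
\]
The quotient of $V$ by $\sum_xE_xV$ is killed by every $E_x$, so it vanishes by Theorem \ref{t:exist}. Thus $V=\bigoplus_xE_xV$, and the $E_x$ are the projections.

There is a constant $c_0$ such that, if $\la$ is dominant and $|\la|>c_0n$, then $\alpha(\la)\geq n$ for some simple root $\alpha$. Suppose that $d(x,o)>c_0n$, and write $o=x+\la$ in an apartment. Let $U$ be the radical of the maximal parabolic subgroup attached to such an $\alpha$. All roots of $U$ are at least $n$ on $\la$, so $U_{x,0}\subset U_{o,n}\subset K$. Since no proper parabolic subgroup is active, $E_xV^K=0$.

Let $B$ be the closed ball of radius $c_0n$ about $o$. We have shown that $V^K\subset\bigoplus_{x\in B}E_xV$. If $d(o,go)>2c_0n$, then $gV^K\subset\bigoplus_{x\notin B}E_xV$. The latter sum is stable under $K$, so $e_KgV^K$ lies in both sums and is zero. \qed

\section{The proofs of the main results}\label{s:proofs}

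\subsection{A subring of the Bernstein center}
We use the following theorem of Bernstein \cite[\S2]{BD}, which holds for covering groups (see also \cite{KS}). The center of the category of smooth $\bC G$-modules is the algebra of regular functions on the variety of conjugacy classes of pairs $(L,\pi)$. Here $L$ is a Levi subgroup and $\pi$ is an irreducible cuspidal representation of $L$. A function acts on the normalized induction of $\pi$ by its value at $(L,\pi)$. It acts on a normalized Jacquet module for $M$ through its pullback to the variety of $M$. In particular, the characteristic function $e$ of the pairs with $L=G$ projects each module onto its largest cuspidal submodule.

Fix a maximal split torus $S$, with cocharacter lattice $\Lambda$ and Weyl group $\mathsf W$. For a Levi subgroup $L$ containing $S$, let $\Lambda_L$ be the sublattice fixed by $\mathsf W_L$, and let $\la_L$ be the average of $\la\in\Lambda$ over $\mathsf W_L$. Let $t_\la\in G$ be the $2|\mu|$-th power of any lifting of $\la(\varpi)$. Commutators of such liftings lie in $\mu$. Hence $\la\mapsto t_\la$ is a well-defined $\mathsf W$-equivariant homomorphism, and $t_\la$ is central in $L$ for $\la\in\Lambda_L$.

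For $N$ divisible by $|\mathsf W|$, put
\[
B_N=B_N^G=\Zp[N\Lambda]^{\mathsf W}.
\]
This is a finitely generated ring, over which $\Zp[N\Lambda]$ is finite. For $f=\sum c_\la[\la]\in B_N$, the formula
\[
(L,\pi)\longmapsto\sum_\la c_\la\,\omega_\pi(t_{\la_L}),
\]
where $\omega_\pi$ is the central character, defines a regular function. So it defines an element $z_f$ of the center, and $f\mapsto z_f$ is a ring homomorphism. For $\la\in N\Lambda_G$, the element $z_{[\la]}$ acts as $t_\la$.

Let $P=MU$ with $M$ containing $S$. On $V_U$, the element $z_f$ acts as the central element $z^M_{f'}$ of $M$, where
\[
f'=\sum_\la c_\la\,\delta_P(t_\la)^{-1/2}[\la].
\]
Since $t_\la$ is a square, $\delta_P(t_\la)^{1/2}$ is a power of $p$. Thus $f\mapsto f'$ maps $B_N^G$ to $B_N^M$, and $B_N^M$ is finite over the image.

\begin{prop}\label{p:key}
Let $K\subset G$ be a compact open pro-$p$ subgroup, and let $\Pi=\Zp[G/K]$. For all sufficiently divisible $N$:
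\begin{enumerate}[(a)]
\item $z_f\Pi\subset\Pi$ for all $f\in B_N$;
\item $\Pi^{K'}$ is a finite $B_N$-module for every compact open subgroup $K'$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on the relative semisimple rank. For a proper standard parabolic subgroup $P=MU$, the module $\Pi_U=\Zp[U\backslash G/K]$ is a finite sum of modules $\Zp[M/K_i]$. Choose $N$ such that the proposition holds for all of these.

Regard $\Pi$ as a module of functions on $G$. Apply Theorem \ref{t:support} to $K\cap H_o$. We obtain a $K$-bi-invariant set $\Omega$, compact modulo the center, with the following property:
\begin{quote}
$(*)$ If a finitely supported function $\phi$ on $K\backslash G/K$, with values in any $\Zp$-module, generates a cuspidal module under left translation, then $\phi$ is supported in $\Omega$.
\end{quote}
Indeed, $\phi(g)=(e_Kg^{-1}\phi)(1)$.

(a) Let $f\in B_N$. By induction, for every $g\in G$ and every proper standard $P$, the image of $gz_f1_K$ in $(\Pi_\bC)_U$ lies in $\Pi_U$. So the class of $z_f1_K$ in $\Pi_\bC/\Pi$ generates a cuspidal module. By $(*)$, this class is supported in $\Omega$.

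Let $\Lambda^0=\{\la\in N\Lambda:\la_G=0\}$, and put $T=\Zp[\Lambda^0]$ and $B^0=T^{\mathsf W}$. Let $G^1$ be the common kernel of the unramified characters of $G$. For $f\in B^0$, the function defining $z_f$ is invariant under twisting by these characters. So $z_f1_K$ is supported in $G^1$. Let $D\subset\Pi$ be the submodule of functions supported in $\Omega\cap G^1$. It is free of finite rank, and
\[
z_f1_K=\phi_0+\phi_1,\qquad\phi_0\in\Pi,\quad\phi_1\in D_\bC.
\]

We bound the denominators of $z_f1_K$ uniformly in $f\in B^0$. Subtracting a constant, we may assume that the sum $f(1)$ of the coefficients of $f$ is zero. Then $z_f$ vanishes on the pairs $(G,\pi)$, so $ez_f=0$.

Consider the coefficients of the images of $g\phi$ in the modules $\Pi_U$, for all $g$ and all proper standard $P$, as linear forms in $\phi\in D$. They are defined over $\Zp$ and take values in $\Zp$ on $\phi_1$. Their common kernel in $D_\bC$ lies in $e\Pi_\bC$. Hence there is an integer $N_1$, independent of $f$, such that $\phi_1\in N_1^{-1}D+e\Pi_\bC$. It follows that
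\[
z_f1_K=(1-e)z_f1_K\in N_1^{-1}(1-e)\Pi.
\]
The projector $e$ commutes with $\operatorname{Aut}(\bC)$, so the finitely supported function $e1_K$ has rational values. Therefore $(1-e)\Pi\subset N_2^{-1}\Pi$ for some integer $N_2$.

Thus $f\mapsto z_f1_K\bmod\Pi$ maps $B^0$ to the finite group $(N_1N_2)^{-1}D/D$. Its kernel
\[
C=\{f\in B^0:z_f\Pi\subset\Pi\}
\]
is a subalgebra of finite index. The annihilator $I$ of the finite $C$-module $B^0/C$ is an ideal of $B^0$, of finite index and contained in $C$. By the Artin--Rees lemma, $I^jT\cap B^0\subset I$ for some $j$. The ring $T/I^jT$ is finite; let $m$ be the exponent of its group of units. Then $[\la]\equiv1\pmod{I^jT}$ for $\la\in m\Lambda^0$. So every $f\in\Zp[m\Lambda^0]^{\mathsf W}$ satisfies $f-f(1)\in I$, and therefore lies in $C$.

Finally, let $\la\in mN|\mathsf W|\Lambda$. Then $\la_G\in N\Lambda_G$ and $\la-\la_G\in m\Lambda^0$. The orbit sum of $\la$ is the product of $[\la_G]$ and the orbit sum of $\la-\la_G$. Both factors preserve $\Pi$. This proves (a), with $N$ replaced by any multiple of $mN|\mathsf W|$.

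(b) Take $N$ as in (a), and consider the $B_N$-linear map
\[
\Pi\longrightarrow\bigoplus_P\ind_P^G(\Pi_U),
\]
where $P$ runs over the proper standard parabolic subgroups. By induction, the $K'$-invariants of the target are finite over $B_N$. The kernel is cuspidal. By $(*)$, applied to $K\cap K'$, its $K'$-fixed vectors are supported in a fixed set that is compact modulo the center. They therefore form a finite module over the ring generated by the $t_\la$ with $\la\in N\Lambda_G$. Since $B_N$ is noetherian, (b) follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:finite}}
Choose an open normal pro-$p$ subgroup $K_1\subset K$, and take $N$ from Proposition \ref{p:key} for $K_1$. The module $\Zp[G/K]$ consists of the right $K$-invariant functions in $\Zp[G/K_1]$, so $B_N$ preserves it. The $z_f$ commute with all $G$-endomorphisms. Hence $B_N$ maps to the center of
\[
\cH_{\Zp}(G,K)\cong\Zp[G/K]^K\subset\Zp[G/K_1]^{K_1},
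\]
and this algebra is finite over $B_N$. The double cosets form a basis over every ring, so $\cH_R(G,K)=\cH_{\Zp}(G,K)\otimes R$. This is finite over the noetherian ring $B_N\otimes R$, and so is its center. \qed

\subsection{Stabilization}
Let $P=MU$. We may assume that $M$ contains $S$ and that $o\in A_S$. Fix an open subgroup $K_1$ with $K_1\cap\mu=1$. For large $n$, the groups $K=K_1\cap G_{o,n}$ form a basis of neighborhoods of $1$, and
\[
K=\Ub_{o,n}K_MU_{o,n},\qquad K_M=K\cap M.
\]
Choose $t=t_\la$, with $\la\in\Lambda_M$, so that conjugation by $t$ strictly contracts $U$. Put $\tau=e_Kte_K$ and $K_j=t^{-j}Kt^j$. For a module $V$ and $v\in V^K$, we have $\tau^jv=t^je_{K_j\cap U}v$, and the groups $K_j\cap U$ exhaust $U$. Therefore
\begin{equation}\label{e:colim}
(V_U)^{K_M}=\varinjlim_jV^{K_j}\cong\varinjlim(V^K,\tau).
\end{equation}
In particular, the projection $V^K\to(V_U)^{K_M}$ carries $\tau$ to $t$, and its kernel is $\bigcup_j\Ker\tau^j$.

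\begin{prop}\label{p:stable}
There is an integer $m$ such that, for every smooth $\Zp G$-module $V$, we have $V^K=\tau^mV^K\oplus\Ker\tau^m$, and $\tau$ is bijective on the first summand. This summand maps isomorphically onto $(V_U)^{K_M}$.
\end{prop}

\begin{proof}
First take $V=\Pi=\Zp[G/K]$, so that $\Pi^K$ is the Hecke algebra $\cH_K$, acting on itself. By Proposition \ref{p:key} for $G$ and for $M$, both $\cH_K$ and $(\Pi_U)^{K_M}$ are finite over some $B_N$. So the kernels of the $\tau^j$ on $\cH_K$ stabilize, say at $j=m$.

If $Q$ is the image of $\cH_K$ in $(\Pi_U)^{K_M}$, the increasing chain $t^{-j}Q$ also stabilizes. Hence $tQ=Q$, which means that $\tau$ is surjective on $\cH_K/\Ker\tau^m$. It follows that $\cH_K=\tau^m\cH_K\oplus\Ker\tau^m$, with $\tau$ bijective on the first summand. This is a decomposition of right $\cH_K$-modules. Tensoring it with $V^K$ gives the general case. The last claim follows from \eqref{e:colim}.
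\end{proof}

\subsection{Proof of Theorem \ref{t:adjoint}}
Let $\cH$ be the algebra of locally constant, compactly supported $R$-valued measures on $G$. Let $\cH_U$ be its module of coinvariants for the right action of $U$, that is, the corresponding space of measures on $G/U$. It is a $(G,M)$-bimodule, and $\cH_U\otimes_MW\cong\ind_P^G(\delta_P\otimes W)$. So the functor $W\mapsto\ind_P^G(\delta_P\otimes W)$ has a right adjoint, which sends $V$ to the $M$-smooth part of $\Hom_G(\cH_U,V)$. We identify this module with $V_{\Ub}$.

Let $\Psi\in\Hom_G(\cH_U,V)$ be $M$-smooth. Choose a compact open pro-$p$ subgroup $K$ with an Iwahori decomposition such that $K_M$ fixes $\Psi$. Let $\beta(\Psi)$ be the class of $\Psi(e_K)$ in $V_{\Ub}$. If $K'\subset K$ is another such group, then $e_{K\cap\Ub}\,e_{K'}\,e_{K_M}=e_K$ in $\cH_U$. So $\beta(\Psi)$ does not depend on $K$. The identity $e_Kg=g\,e_{g^{-1}Kg}$, for $g\in M$, shows that $\beta$ is $M$-equivariant. It is also functorial in $V$.

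Let $K$ and $t$ be as in the preceding subsection. Apply \eqref{e:colim} to $\cH$ with its right action. We get $\cH_Ue_{K_M}=\varinjlim_j\cH e_{K_j}$, and hence
\[
\Hom_G(\cH_U,V)^{K_M}=\varprojlim_jV^{K_j}\cong\varprojlim(V^K,\bar\tau),\qquad\bar\tau=e_Kt^{-1}e_K.
\]
Under this identification, $\beta$ takes the zeroth component and projects it to $V_{\Ub}$. Now apply Proposition \ref{p:stable} to $\Pb$ and $t^{-1}$. The zeroth component identifies the inverse limit with $\bar\tau^mV^K$, and this maps isomorphically onto $(V_{\Ub})^{K_M}$. The groups $K_M$ are arbitrarily small, so $\beta$ is an isomorphism. \qed

\end{document}
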